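# Minimum k-Cut Is Equivalent to Minimum-Weight (k−1)-Clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge3$, we reduce Minimum $k$-Cut on an $n$-vertex weighted graph, in randomized time $\tilde O(n^2)$, to polylogarithmically many instances of Minimum-Weight $(k-1)$-Clique on $O(n)$ vertices. The converse reduction is known, so the two problems have the same complexity. This gives the first algorithm for weighted $k$-cut with exponent below $k-1$, for every $k\ge4$. For integer weights at most $W$, we solve $k$-cut in $Wn^{o(1)}$ times the classical matrix-multiplication bound for detecting a $(k-1)$-clique. On simple graphs this is $n^{\omega k/3+O(1)}$, which answers a question of He and Li.

## 1. Introduction

A *$k$-cut* of a graph is a partition of its vertices into $k$ nonempty parts. Its weight is the total weight of the edges between different parts. Throughout, $k$ is fixed, parallel edges are merged, and edge weights are nonnegative integers bounded by $W\le n^{O(1)}$. Constants may depend on $k$, and $\tilde O$ hides a factor $(\log n)^{O_k(1)}$.

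In *Min-Weight $r$-Clique*, the input is a complete $r$-partite graph with parts of size at most $n$ and polynomially bounded integer edge weights. The task is to find a lightest $r$-clique.

### Previous results

**Weighted graphs.** Karger and Stein [KS] solved Minimum $k$-Cut in time $\tilde O(n^{2k-2})$. Gupta, Harris, Lee and Li [GHLL] obtained $\tilde O(n^k)$, and Li and Vaughn [LV] obtained $\tilde O(n^{k-2}(m+n))$. The best known bound is $\tilde O(n^{k-1})$, due to Vaughn [Vau].

Weighted $(k-1)$-clique reduces to $k$-cut [GLL], so $k-1$ was the natural target exponent. Alman and Vassilevska Williams [AVW, Corollary 39] recently solved Min-Weight $r$-Clique in time $O(n^{r-\varepsilon_0\lfloor r/3\rfloor})$ for a constant $\varepsilon_0>0$. This removed the conditional lower bound for $k$-cut, but gave no faster algorithm for it.

**Simple graphs.** Here $k$-cut is at least as hard as detecting a $(k-1)$-clique [Li]. An $r$-clique can be detected in time $n^{\omega_r+o(1)}$ [NP, EG], where
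$$\omega_r=\omega(r_1,r_2,r_3)$$
is the rectangular matrix multiplication exponent for the most even split $r=r_1+r_2+r_3$ into integers. We have $\omega_r\le\omega\lceil r/3\rceil$, with equality when $3\mid r$.

He and Li [HL] gave an $n^{(1-\varepsilon)k+O(1)}$ algorithm. They asked whether the right bound is $n^{\omega k/3}$ or something larger. Li and Vaughn [LV] reached exponent $6k/7-0.132\ldots+O(1/k)$, and [Vau] improves the cases $k=3,4$.

### New results

Our algorithms are randomized and succeed with high probability.

**Theorem 1.** For every fixed $k\ge3$, Minimum $k$-Cut can be solved in time $\tilde O(n^2)$ plus $\tilde O(1)$ calls to Min-Weight $(k-1)$-Clique, with parts of size at most $n$ and weights of absolute value $O(n^2W)$. Conversely, Min-Weight $(k-1)$-Clique reduces in time $O(n^2)$ to one instance of Minimum $k$-Cut on $O(n)$ vertices.

The first direction is the new one.

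**Corollary 2.**

1. Weighted Minimum $k$-Cut can be solved in time $\tilde O(n^{k-1-\varepsilon_0\lfloor (k-1)/3\rfloor})$.
2. Weighted Minimum 4-Cut is subcubic-equivalent to all-pairs shortest paths.
3. Suppose that, for some fixed $t\ge3$, a $t$-clique can be detected in time $O(n^{ct})$. Then Minimum $k$-Cut with $W\le n^\nu$ can be solved in time $O_k(n^{ck+C})$, where $C$ is independent of $k$.

For small weights we match the matrix-multiplication bound for cliques at each $k$.

**Theorem 3.** For every fixed $k\ge4$, Minimum $k$-Cut can be solved in time $Wn^{\omega_{k-1}+o(1)}$. On simple unweighted graphs the time is $n^{\omega_{k-1}+o(1)}$.

The table compares exponents for simple graphs.

| $k$ | [LV] | Theorem 3 | with $\omega<2.372$ [ADV+] | with $\omega\le9/4$ [OAI] |
|---|---|---|---|---|
| 4 | 2.895 | $\omega$ | 2.372 | 2.25 |
| 7 | 5.847 | $2\omega$ | 4.744 | 4.5 |
| 10 | 8.426 | $3\omega$ | 7.116 | 6.75 |
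| large | $\approx0.857k$ | $\approx\omega k/3$ | $\approx0.791k$ | $\approx0.75k$ |

### Approach

Tree packing gives a vertex order along which an optimal cut changes parts only $O(k)$ times. The cut weight is a sum of terms that each depend on at most two of these breakpoints. This is a clique problem, but with too many variables.

We construct $O(n)$ sets of positions, called patches, each of polylogarithmic size, such that $k-1$ patches contain all the breakpoints. The breakpoints in one patch then form a single variable with $\tilde O(n)$ values.

Sharp bounds on the number of small cuts are known [GHLL, CX]. The patches supply the product structure needed to beat enumeration.

We use several earlier ideas. Sampling down to logarithmic cut size and then exploiting unbreakability comes from [LSS]. Obtaining unbreakability from a tree cut-sparsifier, and perturbing weights to create a strictly light part, come from [LV]. Section 6 adapts the borders and islands of [HL], which build on [KT].

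## 2. Preliminaries

Write $\lambda$ for the minimum $k$-cut weight of $G=(V,w)$. Put
$$w(X,Y)=\sum_{u\in X,\,v\in Y}w_{uv},\qquad d(S)=w(S,V\setminus S),$$
with $w_{vv}=0$.

A *labeling* is a map $x:V\to[k]$, not necessarily onto. It *cuts* the set $\partial x$ of pairs with different labels, and $w(x)=w(\partial x)$. Similarly, $\partial S$ is the set of pairs with exactly one end in $S$. We say that $S$ *separates* those pairs.

Given an order, identify $V$ with $[n]$. A *position* $p\in[n-1]$ is identified with the pair $\{p,p+1\}$. It is a *breakpoint* of $x$ if $x$ cuts it. A *patch* is a set of $\tilde O(1)$ positions. We fix
$$h=12k.$$
The prefix sums $\Sigma(p,p')=w([p],[p'])$ can be computed in time $O(n^2)$. They give the weight between any two intervals in constant time.

It suffices to succeed with constant probability. We repeat $O(\log n)$ times, abort any run that exceeds its stated time or size bounds, and return the lightest $k$-cut found. Graphs of bounded size are trivial in every statement below, so we assume $n$ is large.

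We use four known facts. In B–D the graph is connected.

**Fact A** [Kar, SV]. A minimum 2-cut, and a number $\hat\lambda\in[\lambda,2\lambda]$, can be computed with high probability in time $\tilde O(n^2)$.

**Fact B** ([CQX, Qua]; see [LV, §3.1] for this form). There are weights $y_T\ge0$ on spanning trees, with total $\tau$, and numbers $z_e\ge0$, such that
$$\sum_{T\ni e}y_T\le w_e+z_e,\qquad (k-1)\tau\ge\lambda/3+\sum_e z_e,$$
and such that a tree can be sampled with probability $y_T/\tau$ in time $\tilde O(n^2)$.

**Fact C** ([RST, ADK]; see [LV, §4]). In time $\tilde O(n^2)$ one can compute a laminar family $\mathcal C$ of nonempty proper subsets of $V$, with each vertex in $O(\log n)$ members. With high probability it has the following property, for some $\alpha=\log^{O(1)}n$. For every labeling $x$ there is $\mathcal K\subseteq\mathcal C$ such that every pair in $\partial x$ is separated by a member of $\mathcal K$, and
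$$\sum_{C\in\mathcal K}d(C)\le\alpha\,w(x).$$

The cited results give a hierarchical tree cut-sparsifier, which is this statement for two labels. For more labels, take the union of the families for the label classes. This doubles $\alpha$.

**Fact D** [GHLL, Theorem 1, Lemma 7, Theorem 9]. Let $k\ge3$.

1. For $t\ge1$, at most $n^{O(t)}$ $k$-cuts have weight at most $t\lambda$.
2. Fewer than $2^{k-1}$ nonempty proper sets $S$ have $d(S)<\lambda/(k-1)$.
3. At most $c_kn$ sets $S$ have $d(S)<2\lambda/k$, where $c_k=k^{O(k)}$.

## 3. The patch lemma

This section contains the main argument. It concerns unweighted multigraphs and cuts of logarithmic size.

**Lemma 4.** Let $H$ be a multigraph on the ordered set $V=[n]$ with $\tilde O(n)$ edges, and let $0<\mu=O(\log n)$. Suppose that every partition of $V$ into at least $k$ parts cuts at least $k\mu$ edges of $H$. In time $\tilde O(n^2)$ one can compute patches $P(v)$, for $v\in V$, that with high probability have the following property.

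Let $x$ be any labeling that has at most $h$ breakpoints and cuts at most $(k+1)\mu$ edges of $H$. Let $M\subseteq V$, and let $j\ge1$ be an integer. Suppose that fewer than $(j+1)\mu$ of the cut edges have an endpoint outside $M$. Then there is $A\subseteq V$ with $|A|\le j$ such that every breakpoint of $x$ lies in
$$\bigcup_{v\in A\cup M}P(v).$$

### 3.1 Construction

Let $H^+$ be $H$ together with the path $1,2,\dots,n$. Apply Fact C to $H^+$, and put
$$\Lambda=\lceil\alpha((k+1)\mu+h)\rceil=\tilde O(1).$$

A *cluster* is either $V$ or a member of $\mathcal C$ with at most $\Lambda$ edges of $H^+$ leaving it. The *children* of a cluster are its maximal proper subclusters. They need not cover it. A *portal* of a cluster $Y$ is a vertex of $Y$ incident with an edge of $H^+$ leaving $Y$. Each cluster has at most $\Lambda$ portals.

**Cheap sets.** For a cluster $Y$, call $S\subseteq Y$ *cheap in $Y$* if fewer than $\mu$ edges of $H$ join $S$ to $Y\setminus S$. The next claim is a local version of the argument of [GHLL, Lemma 7].

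*Claim. At most $2^{k-1}$ cheap sets in $Y$ have any given intersection with the portals of $Y$.*

*Proof.* Fix one such set $S_0$. For any such set $S$, the difference $S\triangle S_0$ contains no portal. Hence every edge of $H$ leaving $S\triangle S_0$ lies inside $Y$ and is separated by $S$ or by $S_0$.

Start with the partition $\{V\}$. While some difference $S\triangle S_0$ is not a union of current parts, refine the partition by it. Each step adds at least one part.

If the partition reaches $k$ or more parts, it first does so within $k-1$ steps. Its cut edges then lie in the boundaries, within $H[Y]$, of at most $k$ cheap sets, including $S_0$. There are fewer than $k\mu$ such edges, a contradiction.

The process therefore ends with at most $k-1$ parts, and every difference is a union of these parts. ∎

Let $B(Y)$ consist of the following positions:

- the path edges leaving $Y$;
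- the path edges between $S$ and $Y\setminus S$, for every cheap $S$ whose indicator changes at most $h$ times along the ordered set $Y$.

Such sets $S$ have $O(\Lambda^h)$ possible intersections with the portals, and each contributes at most $h$ positions. By the claim, $|B(Y)|=\tilde O(1)$. Applying the definition to label classes gives the following.

> **(∗)** If a labeling has at most $h$ breakpoints and cuts fewer than $\mu$ edges of $H[Y]$, then all its breakpoints with both ends in $Y$ belong to $B(Y)$.

To compute $B(Y)$, fix the intersection with the portals and assign the remaining vertices to $S$ or $Y\setminus S$ one at a time. Discard a partial assignment if it has no cheap extension. This is a minimum-cut test, decided by at most $\lceil\mu\rceil$ flow augmentations in time $\tilde O(n)$.

By the claim, the search tree has $O(|Y|)$ nodes. Since $\sum_Y|Y|=O(n\log n)$, all the sets $B(Y)$ are computed in time $\tilde O(n^2)$.

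**The sibling graph.** Define a graph $\Gamma$ on the clusters. Two children $Y,Y'$ of the same cluster $X$ are adjacent if either

- an edge of $H^+$ joins them, or
- some interval of the ordered set $X$ meets both, and meets at most $\Lambda$ children of $X$ in total.

The first rule gives $Y$ at most $\Lambda$ neighbors. For the second rule, note that $Y$ is a union of at most $\Lambda$ intervals of $V$, because $H^+$ contains the path. Every neighbor under this rule is among the first $\Lambda$ distinct children met when scanning $X$ leftward or rightward from one of these intervals.

Thus $\Gamma$ has maximum degree at most $\Lambda+2\Lambda^2$. The scans construct it in time $\tilde O(n^2)$.

**The patches.** The *anchors* of a vertex $v$ are

- all clusters $X$ containing $v$, and
- for each such $X$, the children of $X$ that contain a portal of $X$.

Let $P(v)$ be the union of $B(Y)$ over all clusters $Y$ within distance $2h+1$ in $\Gamma$ of an anchor of $v$. There are $O(\Lambda\log n)$ anchors, so $|P(v)|=\tilde O(1)$. Note that $B(V)\subseteq P(v)$ for every $v$.

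### 3.2 Proof of the covering property

Fix $x$, $M$ and $j$ as in the lemma. Let $J$ be the multiset of edges of $H$ cut by $x$.

**Step 1: few children differ from their parent.** The labeling cuts at most $(k+1)\mu+h$ edges of $H^+$. The family $\mathcal K$ from Fact C therefore has total boundary at most $\Lambda$. All its members are clusters. Since $H^+$ is connected, $|\mathcal K|\le\Lambda$.

Consider a cluster $X$, and remove from it every child that contains a member of $\mathcal K$. By laminarity, no member of $\mathcal K$ separates two remaining vertices. These vertices thus have a common label $a_X$. If none remain, choose $a_X$ arbitrarily.

Call a vertex of $X$ *deviant* if its label is not $a_X$. Call a child of $X$ *active* if it contains a deviant vertex. Every deviant vertex lies in a child, and at most $\Lambda$ children are active.

A *group* of $X$ is a connected component of the subgraph of $\Gamma$ induced by the active children of $X$. We show that every group has diameter at most $2h+1$.

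The deviant vertices form at most $h+1$ intervals of the ordered set $X$. Each interval meets only active children, so the children it meets form a clique of $\Gamma$. These cliques cover the active children. A shortest path in a group uses at most two vertices from each clique, which gives the bound.

**Step 2: heavy clusters and free groups.** Call a cluster *heavy* if it contains a vertex of $M$ or contains both ends of at least $\mu$ edges of $J$. Every cluster containing a heavy cluster is heavy.

If $V$ is not heavy, then (∗) puts all breakpoints in $B(V)$, and any one-element set $A$ works. So assume $V$ is heavy. The *owner* of an edge of $H^+$ is the smallest heavy cluster containing both its ends.

A group of a heavy cluster $X$ is *free* if none of its members is heavy and none contains a portal of $X$. Let $U$ be the union of the members of a free group.

An edge of $H^+$ leaving $U$ stays in $X$, because $U$ contains no portal of $X$. Its other end is not deviant, since otherwise that end would lie in an active child belonging to the same group. This has three consequences.

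- **(F1)** Every edge touching $U$ has owner $X$. Indeed, it lies in $X$ and has an end in a child that is not heavy.
- **(F2)** No edge touches two different free groups of $X$.
- **(F3)** Let $x_U$ equal $x$ on $U$ and $a_X$ on $V\setminus U$. Then $x_U$ cuts exactly those edges of $H^+$ that touch $U$ and are cut by $x$.

Call a free group *costly* if at least $\mu$ edges of $J$ touch its union.

**Step 3: choosing $A$.** Put into $A$:

1. one vertex from the union of each costly group;
2. one vertex from each inclusion-minimal heavy cluster that is disjoint from $M$ and has no costly group.

Charge a vertex of the first kind to the edges of $J$ touching its group. Charge a vertex of the second kind to the edges of $J$ inside its cluster. By minimality, that cluster owns all those edges.

Each charged set has at least $\mu$ edges. The sets are pairwise disjoint, by ownership and (F1)–(F2). Every charged edge has an endpoint outside $M$, because the unions of free groups and the clusters in item 2 avoid $M$. Hence $|A|\mu<(j+1)\mu$, and so $|A|\le j$.

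Every heavy cluster contains a minimal heavy cluster. Consequently, every heavy cluster meets $A\cup M$.

**Step 4: covering the breakpoints.** Let $f$ be a breakpoint, and let $X$ be its owner. At least one end of $f$ is deviant in $X$, so it lies in an active child $Y$.

We have $f\in B(Y)$. If $f$ leaves $Y$, this holds by definition. Otherwise $Y$ is not heavy, by the choice of $X$, and (∗) applies.

Consider the group containing $Y$. In each of the following cases, it contains an anchor of some $v\in A\cup M$.

- If some member is heavy, take $v$ in that member.
- If some member contains a portal of $X$, take any $v\in X\cap(A\cup M)$.
- If the group is costly, take the vertex chosen for it.

In these cases the diameter bound gives $f\in B(Y)\subseteq P(v)$.

In the remaining case the group is free and not costly. By (F3), the labeling $x_U$ has at most $h$ breakpoints, including $f$, and cuts fewer than $\mu$ edges of $H$. Applying (∗) to the cluster $V$ gives $f\in B(V)$. This set is contained in every patch, and $A\cup M$ is nonempty. This proves Lemma 4. ∎

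## 4. Covering an optimal cut by k−1 patches

We first produce the inputs for Lemma 4. For a set $J$ of pairs, let $|J|_H$ count the edges of $H$ on those pairs.

**Lemma 5.** Let $G$ be connected and $k\ge3$. In time $\tilde O(n^2)$ one can compute an order of $V$, a number $\mu=\Theta(\log n)$, and a multigraph $H$ on $V$ with $\tilde O(n)$ edges, with the following guarantee. Fix in advance a labeling $x$ with $w(x)\le\lambda$, and $O(1)$ sets $J$ of pairs with $w(J)\le\lambda$. With probability $\Omega(1)$:

- **(a)** $x$ has at most $h$ breakpoints;
- **(b)** every partition into at least $k$ parts cuts at least $k\mu$ edges of $H$;
- **(c)** each fixed set satisfies $|J|_H<\left(\dfrac{k\,w(J)}{\lambda}+\dfrac1{2k}\right)\mu$.

*Proof.* Sample $T$ by Fact B, and put $z=\sum_ez_e$. Then
$$\mathbb E\,|T\cap\partial x|\le(k-1)\frac{\lambda+z}{\lambda/3+z}\le3k.$$
Order $V$ by first visits in a depth-first traversal of $T$. The traversal uses each edge twice, so $x$ has at most $2|T\cap\partial x|$ breakpoints. By Markov's inequality, (a) holds with probability at least $1/2$.

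Let $\epsilon>0$ be a small constant and $K$ a large constant. Using Fact A, guess among $O(1)$ candidates a number $\lambda_0$ with $\lambda_0\le\lambda\le(1+\epsilon)\lambda_0$. Set
$$\gamma=\frac{K\log n}{\lambda_0},\qquad \mu=\frac{(1-\epsilon)K\log n}{k}.$$
Independently give each pair $e$ multiplicity $\lfloor\gamma w_e\rfloor$ or $\lceil\gamma w_e\rceil$, with mean $\gamma w_e$.

Let $t\ge1$ be an integer. By a Chernoff bound, a $k$-cut with weight in $[t\lambda,(t+1)\lambda)$ receives fewer than $k\mu$ edges with probability $n^{-\Omega(\epsilon^2Kt)}$. Fact D(1) and a union bound give (b) with high probability.

Another Chernoff bound shows that, with high probability, each fixed $J$ receives at most
$$\gamma w(J)+\frac{\epsilon\gamma\lambda}{k}
\le\left(\frac{k\,w(J)}\lambda+\epsilon\right)\frac{1+\epsilon}{1-\epsilon}\,\mu$$
edges. For small $\epsilon$ this gives (c).

Finally, as in [NI], extract $\lceil k\mu\rceil$ maximal spanning forests one after another, and let $H$ be their union. For any partition, either every forest contains a cut edge or $H$ contains all the cut edges. So (b) and (c) are preserved. ∎

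Lemmas 4 and 5 immediately cover an optimum by $k$ patches. The next proof saves one patch.

**Theorem 6.** For $k\ge2$ and any graph with at least $k$ vertices, one can compute in time $\tilde O(n^2)$ an order and a family of $O(n)$ patches with the following property. With probability $\Omega(1)$, some minimum $k$-cut has at most $12k$ breakpoints, and they lie in the union of $k-1$ patches.

*Proof.* We use induction on $k$. For $k=2$, compute a minimum cut, list one side first, and use its single breakpoint as a patch. Now let $k\ge3$.

**Creating a light part.** Multiply all weights by $n$. Then choose a vertex $r$ and add 1 to the weight of every pair containing $r$. The added weight totals $n-1$, so every new optimum is an old optimum. The new graph is connected. From now on $w$, $d$ and $\lambda$ refer to it.

Fix a minimum $k$-cut $x$. A part $S$ not containing $r$ has $d(S)\equiv|S|\pmod n$. For the part containing $r$, the residue is the sum of the sizes of the other $k-1\ge2$ parts. Thus the boundary weights of the parts are not all equal. They sum to $2\lambda$, so some part $S$ satisfies
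$$d(S)<2\lambda/k.$$

Apply Lemma 5 to $x$ and the sets $\partial x$, $\partial S$ and $\partial x\setminus\partial S$. Then apply Lemma 4, and condition on the success of both. By (c),
$$|\partial x|_H<(k+1)\mu,\qquad |\partial S|_H<3\mu.$$

**Listing candidates for $S$.** Apply the covering property to the two-label partition $(S,V\setminus S)$, with $j=2$ and $M=\emptyset$. Its at most $h$ breakpoints lie in some $P(u)\cup P(v)$.

Enumerate all $\tilde O(n^2)$ nonempty proper sets with such a description, representing each by its intervals. Compute their boundary weights by prefix sums and remove duplicates. Keep the $c_kn$ lightest in a sorted list $\mathcal S$. By Fact D(3), $S\in\mathcal S$.

The algorithm now guesses, by a coin flip, which of two cases holds.

**Case 1: $d(S)<\lambda/(k-1)$.** By Fact D(2), $S$ is among the first $2^{k-1}$ members of $\mathcal S$. Guess it, and recurse on $G-S$ with parameter $k-1$.

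Any minimum $(k-1)$-cut of $G-S$, together with $S$, is a minimum $k$-cut of $G$. Append $S$ to the recursive order, and add a patch containing the position just before $S$. This adds one breakpoint and one patch to the cover.

**Case 2: $d(S)\ge\lambda/(k-1)$.** For each $S'\in\mathcal S$ with $|\partial S'|_H<3\mu$, let $M(S')$ contain both endpoints of every edge of $H$ leaving $S'$. Define
$$P(S')=\bigcup_{v\in M(S')}P(v).$$
This set has size $\tilde O(1)$ and is computed in time $\tilde O(n)$. Output all the patches $P(S')$ and $P(v)$.

In this case
$$\frac{k\,w(\partial x\setminus\partial S)}{\lambda}\le\frac{k(k-2)}{k-1}=k-1-\frac1{k-1}.$$
By (c), $|\partial x\setminus\partial S|_H<(k-1)\mu$. Hence Lemma 4 applies to $x$ with $M=M(S)$ and $j=k-2$. The breakpoints of $x$ lie in $P(S)$ and $k-2$ further patches. ∎

## 5. The equivalence

A *pairwise program* is a minimization problem over variables with explicitly listed domains, in which every constraint and every term of the objective involves at most two variables.

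A pairwise program with $r\ge2$ variables is an instance of Min-Weight $r$-Clique. Use one part for each variable and one vertex for each value. Assign each term to a pair of parts that determines it, and give a prohibitively large weight to pairs that violate a constraint.

**Lemma 7.** Suppose we are given an ordered graph on $N$ vertices, $O(N)$ patches, and integers $j\ge1$ and $\ell\le k$, with $j=O(1)$. In time $\tilde O(N^2)$ one can construct $O(1)$ pairwise programs, each with $j$ variables and domains of size $\tilde O(N)$. Their feasible solutions describe exactly the labelings that use $\ell$ labels and have at most $h$ breakpoints, all covered by $j$ patches. The objective is the weight of the labeling.

*Proof.* We make one program for each *template*, which consists of:

- a number $b\le h$ of breakpoints;
- labels $c_0,\dots,c_b$, with consecutive labels different and exactly $\ell$ distinct values;
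- a map $g:[b]\to[j]$.

Variable $t$ is a tuple $(p_a)_{a\in g^{-1}(t)}$ of positions lying in a common patch. It has $\tilde O(N)$ possible values. The constraints are $p_a<p_{a+1}$.

Put $p_0=0$ and $p_{b+1}=N$, and give the interval $(p_a,p_{a+1}]$ the label $c_a$. The weight of this labeling is
$$\sum_{\substack{a<a'\\c_a\ne c_{a'}}}
\Big(\Sigma(p_{a+1},p_{a'+1})-\Sigma(p_a,p_{a'+1})-\Sigma(p_{a+1},p_{a'})+\Sigma(p_a,p_{a'})\Big).$$
Each prefix sum and each constraint involves at most two variables. ∎

**Proof of Theorem 1.** Apply Theorem 6, and then Lemma 7 with the original weights, $j=k-1$ and $\ell=k$. Every feasible solution is a $k$-cut, and with constant probability one of them is optimal.

We obtain $O(1)$ clique instances with parts of size $\tilde O(n)$ and weights of absolute value $O(n^2W)$. Split each part into pieces of size at most $n$. Trying all combinations of pieces gives $\tilde O(1)$ instances of the required size.

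For completeness we give the converse, following [GLL]. Shift the clique weights to be nonnegative, and give prohibitively large weight to pairs within a part. This yields a complete graph on $n'=O(n)$ vertices with weights $c_{uv}\in[0,C]$.

Set $w_{uv}=C-c_{uv}$. Add a vertex $z$, and choose the weights $w_{zv}$ so that every other vertex has degree $D=kn'C+1$. Given a $k$-cut, let $U$ be the set of vertices outside the part of $z$.

If $|U|\ge k$, the cut has weight at least $k(D-n'C)>(k-1)D$. Otherwise $U$ consists of $k-1$ singleton parts, and the weight is
$$(k-1)D-\binom{k-1}2C+\sum_{\{u,v\}\subseteq U}c_{uv}\ \le\ (k-1)D.$$
So a minimum $k$-cut gives a minimum-weight clique. ∎

**Proof of Corollary 2.** Part 1 follows from the bound of [AVW] stated in the introduction. Part 2 follows because Min-Weight Triangle is subcubic-equivalent to all-pairs shortest paths [VW].

For part 3, merge the variables into $t$ groups, each with $\tilde O(n^{\lceil(k-1)/t\rceil})$ assignments. Enumerate the weights of the $\binom t2$ edges of the desired clique, in increasing order of their sum. There are $O(n^{(\nu+2)\binom t2})$ choices, and each leaves an unweighted $t$-clique instance. A witness is found by repeatedly halving the parts. ∎

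## 6. Small weights

Corollary 2(3) already gives $n^{\omega k/3+O(1)}$ on simple graphs. To prove Theorem 3 we must remove the polynomial cost of the clique weights. We show that variables with large interactions have correspondingly small domains.

Let $k\ge4$. We may assume $G$ is connected. Otherwise the optimum is zero, or it is assembled from minimum $k'$-cuts of the components with $k'<k$. Those are handled by induction, using Fact A and Theorem 1 for $k'\le3$.

Let $Z$ be a set of $k$ vertices of smallest degree, and let $d^*$ be the largest degree in $Z$. Cutting off $k-1$ vertices of $Z$ shows that $\lambda\le(k-1)d^*\le knW$. In particular,
$$d(v)\ge d^*\ge\frac{\lambda}{k-1}\qquad\text{for all }v\notin Z.\tag{1}$$

### 6.1 Borders and islands

**Lemma 8.** In time $\tilde O(n^2)$ one can partition $V$ into $N=\tilde O(nW/\lambda)$ *blocks*. Each block is a singleton or has at least $k$ vertices, and the vertices of $Z$ are singleton blocks. With high probability, for every minimum $k$-cut $x$ there are a set $I$ of $i\le k-1$ vertices, the *islands*, and a labeling $\beta$, the *border*, such that:

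1. each island is a singleton part of $x$ and lies in a block of size at least $k$;
2. $\beta$ is constant on blocks, uses $k-i$ labels, and agrees with $x$ outside $I$;
3. $\displaystyle w(\beta)\le\lambda-i\Big(1-\frac1{2k}\Big)\frac{\lambda}{k-1}$.

*Proof.* Apply Fact C to $G$. Put $\rho=k+2k\alpha$ and $\theta=\hat\lambda/(8k^2)$.

If $\rho W>\theta$, then $n=\tilde O(nW/\lambda)$. In that case use singleton blocks, $I=\emptyset$ and $\beta=x$. From now on assume $\rho W\le\theta$.

**The blocks.** Call $C\in\mathcal C$ *big* if $d(C)\le\alpha\hat\lambda$ and $|C|>\hat\lambda/(4kW)$. Since $\sum_C|C|=O(n\log n)$, there are $\tilde O(nW/\lambda)$ big sets.

A *region* is a maximal set of vertices no two of which are separated by a big set. By laminarity there are $\tilde O(nW/\lambda)$ regions. The total weight between regions is at most the total boundary of the big sets, which is $\tilde O(nW)$.

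From each region remove the vertices of $Z$ and the vertices that send weight more than $\theta$ out of the region. This removes $\tilde O(nW/\lambda)$ vertices in all. If at least $k$ vertices of a region remain, they form a block. All other vertices form singleton blocks. This gives the bound on $N$.

**The border.** Fix $x$, and take $\mathcal K$ from Fact C. Let $R$ be the union of $Z$ and all members of $\mathcal K$ that are not big.

Such a member $C$ has size at most $\lambda/(2kW)$. By (1), each vertex of $C\setminus Z$ sends weight at least $\lambda/(2k)$ out of $C$. Since $\sum_{C\in\mathcal K}d(C)\le\alpha\lambda$, we get $|R|\le\rho$.

In a region $D$, no member of $\mathcal K$ separates two vertices of $D\setminus R$. These vertices therefore share a label $a_D$. If $v\in D$ lies in a nonsingleton block, then by (1),
$$w(v,D\setminus R)\ge d(v)-\theta-\rho W\ge d(v)-\frac{\lambda}{2k^2}\ge\Big(1-\frac1{2k}\Big)d(v).\tag{2}$$

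Let $I$ be the set of these vertices $v$ with $x(v)\ne a_D$. By (2), relabeling any one of them to $a_D$ strictly decreases the weight. Since $x$ is a minimum $k$-cut, each must be a singleton part.

Let $\beta$ be obtained by relabeling all of $I$ in this way. Each set $D\setminus R$ is disjoint from $I$, so properties 1 and 2 hold. All edges touching $I$ were cut by $x$. The edges counted in (2) are not cut by $\beta$, and they are distinct for distinct islands. Together with (1), this gives property 3. ∎

Fix a minimum $k$-cut with its islands and border. Guess $i$, and put $j=k-1-i$. Let $G'$ be the graph obtained by contracting the blocks. It is connected and has $N\ge k$ vertices. Its minimum $k$-cut weight $\lambda'$ is at least $\lambda$.

We describe the border by $j$ variables with domains of size $\tilde O(N)$.

- **If $i=0$,** then $\lambda'=\lambda$, and any minimum $k$-cut of $G'$ can serve as the border. Apply Theorem 6 and Lemma 7 to $G'$.
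- **If $1\le i\le k-2$,** property 3 gives
$$\frac{k\,w(\beta)}{\lambda'}\le k-i-\frac{i}{2(k-1)}<j+1-\frac1{2k}.$$
Apply Lemmas 5 and 4 to $G'$, with $M=\emptyset$. With constant probability, $\beta$ has at most $h$ breakpoints and they are covered by $j$ patches. Apply Lemma 7 with $\ell=k-i$.
- **If $i=k-1$,** then $j=0$ and $\beta$ is constant.

### 6.2 Excluding heavy borders

The objective terms in Lemma 7 can be large and cancel each other. To compute with them modulo a small number, we first exclude all solutions of large total weight.

**Lemma 9.** Each border program can be replaced by $n^{o(1)}$ programs, obtained by adding constraints on at most two variables, with the following guarantee. Fix a feasible labeling of weight at most $\lambda$. With probability at least $1/2-o(1)$, it remains feasible in one of the new programs, and every labeling feasible in any of them has weight less than
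$$L_0=2(h+1)\hat\lambda\ln n.$$
Each new constraint can be evaluated in time $\tilde O(1)$, after $\tilde O(n^2)$ preprocessing.

*Proof.* Sample each pair $u<v$ of $G'$ independently with probability $\min\{1,w_{uv}/(2\hat\lambda)\}$. Give it an independent uniform coefficient $\xi_{uv}\in[n^{h+1}]$. Regard labels as integers, and define the linear function
$$\phi(\beta)=\sum_{uv\text{ sampled}}\xi_{uv}\big(\beta(u)-\beta(v)\big).$$

The fixed labeling cuts no sampled pair with probability at least $1/2$, and then its $\phi$-value is zero.

A labeling of weight at least $L_0$ avoids the sample with probability at most $n^{-h-1}$. Given that it cuts a sampled pair, its $\phi$-value is zero with probability at most $n^{-h-1}$. There are $O(n^h)$ feasible labelings. So with probability $1-O(1/n)$, all those with $\phi=0$ have weight less than $L_0$.

It remains to impose $\phi=0$ by pairwise constraints. In the notation of Lemma 7,
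$$\phi(\beta)=\sum_{a=1}^b(c_a-c_{a-1})\,\phi(\mathbf 1_{>p_a}).$$
All the values $\phi(\mathbf 1_{>p})$ can be precomputed in time $\tilde O(n^2)$. After shifting, the condition says that $j$ nonnegative integers of size $n^{O(1)}$, one determined by each variable, have a prescribed sum.

We now use the method of Abboud, Lewi and Williams [ALW]. Write these integers in base $2^{\lceil\sqrt{\log n}\rceil}$, as digit vectors $u_1,\dots,u_j$ of length $O(\sqrt{\log n})$. Enumerate the carries. For each choice, the condition becomes $\sum_tu_t=\sigma$ for a known vector $\sigma$.

Next enumerate the values of all the inner products $\langle u_t,u_{t'}\rangle$ and $\langle u_t,\sigma\rangle$. They determine $\|\sum_tu_t-\sigma\|^2$, and we keep the choices for which it is zero. Prescribing an inner product constrains at most two variables. There are $2^{O(\sqrt{\log n})}$ choices in total. ∎

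### 6.3 Proof of Theorem 3

**Adding the islands.** Order $V$ block by block, following the order of $G'$. To each program from Lemma 9 add variables $v_1,\dots,v_i$. When $j=0$, start from the empty program instead.

The new variables must be distinct. They range over the vertices of degree at most $\hat\lambda$ in nonsingleton blocks. The true islands qualify, because they are parts of a cut of weight $\lambda$. Extend the template to specify which border interval contains each $v_t$. This adds only pairwise constraints, and it fixes the labels $\beta(v_t)$.

Detach the $v_t$ from $\beta$ as singleton parts. Every block keeps a vertex, since $i<k$, so the result has exactly $k$ parts. Its weight is
$$w(\beta)+\sum_{t}w\big(v_t,\beta^{-1}(\beta(v_t))\big)-\sum_{\substack{t<t'\\\beta(v_t)=\beta(v_{t'})}}w_{v_tv_{t'}}.\tag{3}$$
By prefix sums, the middle sum splits into terms that each involve one island and at most one breakpoint.

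When $j=0$, the middle sum is $\sum_td(v_t)$. In this case we further restrict the islands to degrees in $[d^*,d^*+kW]$. This keeps the optimum: the islands lie outside $Z$, and exchanging an island $v$ for a vertex of $Z$ changes (3) by at most $d^*-d(v)+kW$.

We now have $n^{o(1)}$ pairwise programs in $i+j=k-1$ variables. With constant probability, one contains a minimum $k$-cut and all feasible values lie in $[0,L)$, where $L=L_0+k\hat\lambda$. Put
$$q=\lceil L/W\rceil+2.$$
Since $N\le n$ and $N=\tilde O(nW/\lambda)$,
$$qN=\tilde O(n).\tag{4}$$

**Passing to triangles.** Split the variables into three groups of sizes $r_1,r_2,r_3$, as evenly as possible. If $j\ge1$, put a border variable in group 1. If $j\ge2$, put another in group 2.

Let $D_a$ be the set of internally feasible assignments to group $a$, so $|D_a|=\tilde O(n^{r_a})$. Join compatible assignments from different groups. Triangles then correspond to feasible solutions.

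Assign edge costs $c_e$ as follows. Terms linking two groups go on the edges between them. Constants and terms internal to group 1 or 2 go on $D_1D_2$ edges. Terms internal to group 3 go on $D_1D_3$ edges. Write
$$c_e=Wb_e+\ell_e,\qquad 0\le\ell_e<W.$$
For $a=1,2$, let $Q_a$ be the set of residues $b_e\bmod q$ that occur on $D_aD_3$ edges. We claim that
$$|Q_a|\,|D_a|=\tilde O(n^{r_a})\qquad(a=1,2).\tag{5}$$

- If group $a$ contains a border variable, (5) follows from (4).
- If group 2 contains none, then $j\le1$. The $D_2D_3$ edges carry only terms from the last sum in (3). Their costs have absolute value $O(W)$, so $|Q_2|=O(1)$.
- If group 1 contains none, then $j=0$. The $D_1D_3$ edges carry such terms together with $r_3$ degrees from $[d^*,d^*+kW]$. Their costs lie in an interval of length $O(W)$, so $|Q_1|=O(1)$.

**One matrix product.** For $a=1,2$, form a matrix $F_a$ with rows indexed by $D_a\times Q_a$ and columns indexed by $D_3$. Its entry in row $(y_a,s_a)$ and column $y_3$ is $\ell_e$ if $e=y_ay_3$ is an edge with $b_e\equiv s_a\pmod q$. All other entries are $\infty$.

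Compute the min-plus product of $F_1$ and $F_2^{\mathsf T}$. For finite entries in $[0,W)$, this costs $\tilde O(W)$ times an ordinary matrix product of the same dimensions [Zwi]. By (5), the time is $Wn^{\omega_{k-1}+o(1)}$.

Every triangle has total cost in $[0,L)$, and its three values $\ell_e$ sum to less than $3W$. Its three values $b_e$ therefore sum to an integer in $[-2,q-3]$. This integer is determined by its residue modulo $q$.

Consider a finite product entry indexed by $(y_1,s_1)$ and $(y_2,s_2)$, where $y_1y_2$ is an edge. For all triangles represented by this entry, the residue is $b_{y_1y_2}+s_1+s_2$. Let $b^*\in[-2,q-3]$ have that residue. The cheapest of these triangles has cost exactly
$$Wb^*+\ell_{y_1y_2}+(\text{the product entry}).$$

Every triangle is represented by some entry. Take the best entry, and recover the third vertex by scanning $D_3$.

Building the graphs and matrices takes time $\tilde O(n^{r_1+r_2}+n^{r_1+r_3}+n^{r_2+r_3})$, and each of these exponents is at most $\omega_{k-1}$. Summing over the $n^{o(1)}$ programs and $O(\log n)$ repetitions proves Theorem 3. ∎
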